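# Quantization method for stochastic scheduling on identical machines with a sublogarithmic guarantee

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a policy that schedules $n$ independent random jobs without preemption on $m\ge2$ identical machines, the cost being the expected total weighted completion time. It runs in expected polynomial time. For arbitrary weights and distributions, its cost is within a factor $(\ln n)^{1/m+o(1)}$ of the optimum. The method combines a quantization of the processing times, adapted to their laws, with a rule that reacts to the jobs currently running. Examples show that no fixed list achieves this guarantee, and that the exponent $1/m$ is optimal against policies that learn the length of a job when they start it.

**Keywords**: Stochastic scheduling, Parallel machines, Approximation algorithms, Adaptive policies, Quantization.

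**MSC classification**: 90B36, 68W25, 93E20, 60E15.

## 1 Introduction

The object of this paper is an approximation algorithm for stochastic scheduling whose guarantee does not depend on the laws of the processing times. It is obtained by quantizing the discrete-time chain embedded in a schedule.

There are $n$ jobs and $m$ identical machines. Job $j$ has a weight $w_j$ and a random length $p_j$. The lengths are independent and their laws are known. A job cannot be interrupted, and its length is observed only when it ends. The controller chooses which job to start and when, using what has been observed so far. The aim is to minimize $\mathbb E\sum_jw_jC_j$, where $C_j$ is the completion time of job $j$.

Rothkopf [13] solved the case $m=1$. For several machines, Möhring, Schulz and Uetz [11] gave guarantees that grow with the largest coefficient of variation of the lengths; see [3] for a recent improvement. For general laws, the best earlier guarantee free of this parameter is $O(\log^2n+m\log n)$. It is due to Im, Moseley and Pruhs [9] and requires unit weights. Gupta, Moseley and Zhou [6] asked whether one can avoid both the dependence on the variation and the linear dependence on $m$. They obtained $\widetilde O(\sqrt m)$ for Bernoulli jobs, whose length is either zero or one known value. For such jobs, quasi-polynomial time allows a ratio $O(\log n)$ [1], and even $1+\varepsilon$ [8]. Computing the optimal value is #P-hard [12]. None of these works answers the question of [6] for general laws.

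We answer it for general laws and general weights. With $L=\ln\ln n$, our policy has approximation ratio

$$O\Big((\ln n)^{1/m}\,L^7\,\min\big\{(1+L/m)^m,\ e^{2\sqrt L}\big\}\Big).\tag{1.1}$$

This is $O(L^9\sqrt{\ln n})$ for every $m\ge2$, and it is $(\ln n)^{o(1)}$ as soon as $m\to\infty$. For fixed $m$, every list policy can lose a factor of order $\ln n/L$, so (1.1) requires adaptivity. The guarantee holds even against a controller who is told each length when the job starts. Against that controller, the exponent $1/m$ cannot be improved. We do not obtain a constant ratio.

A related method is that of de Saporta and Dufour [14] for impulse control of piecewise deterministic Markov processes. They apply backward induction to the embedded chain, and they discretize that chain on grids fitted to its law. We borrow the idea of fitting grids to the law, but none of their theorems. Here, backward induction on the chain of job starts gives a Poisson lower bound for every policy. Quantizing each length at its own tail quantiles then gives $O(L)$ rankings of the jobs, where a geometric time grid would give about $\ln n$. The use of geometric levels of remaining jobs, with the riskiest jobs postponed at each level, comes from [6, 9].

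One difficulty remains when $m$ is small. The cost may come from very rare events in which all machines are blocked, and our grids do not resolve such small probabilities. We treat these events adaptively: the identities of the running jobs indicate which time scale is becoming dangerous. This information is recorded in a multiplicative potential, of the kind used in online learning [10] and load balancing [2]. A small random reserve of jobs keeps the resulting loss from growing with $m$.

Section 2 fixes the model and Section 3 introduces the grids. Section 4 proves two lower bounds on the optimal cost. The policy is defined and analyzed in Section 5, and the examples are in Section 6. The Appendix collects estimates on the Poisson law.

## 2 Definitions and assumptions

Let $J$ be the set of jobs. For $X\subset J$ and $t\ge0$, set

$$w(X)=\sum_{j\in X}w_j,\qquad b_j(t)=\mathbb P(p_j>t),\qquad b(X,t)=\sum_{j\in X}b_j(t).$$

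We write $x\lesssim y$ if $x$ is at most an absolute constant times $y$.

**Assumption 2.1.** *Each $p_j$ is nonnegative and takes finitely many values. The values, their probabilities and the weights are rational and form the input. Moreover $m\ge2$, $n\ge16$ and $\min_jw_j=2$.*

The last two conditions can be met by adding jobs of length zero and rescaling the weights.

A policy starts the jobs in some order $j_1,\dots,j_n$, each on a free machine, at times $S_{j_1}\le\dots\le S_{j_n}$. Thus $C_j=S_j+p_j$. The sequence $(j_i,p_{j_i})$ is the *embedded chain*. A policy is *informed* if its $i$-th decision is a function of $p_{j_1},\dots,p_{j_{i-1}}$ and of an independent random seed. It is *non-anticipative* if, in addition, it uses only what is observable at the time of the decision. Under an informed policy, $S_j$ is independent of $p_j$.

Write $\mathrm{Poi}(x)$ for a Poisson variable of mean $x$, and set

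$$g(x)=\mathbb P(\mathrm{Poi}(x)\ge m)\quad(x>0),\qquad g(x)=0\quad(x\le0).$$

For each *level* $\ell\in\mathbb Z$, let $D_\ell=4^\ell$ and $J_\ell=\{j:w_j\le D_\ell\}$. Let $N$ be the least integer with $D_N\ge w(J)$. Define

$$\mu_\ell(t)=\min\Big\{\sum_j(1-z_j)b_j(t):\ z\in[0,1]^J,\ \sum_jw_jz_j\le D_\ell,\ z=0\text{ outside }J_\ell\Big\}.\tag{2.1}$$

This is a lower bound on the expected number of jobs longer than $t$ once a set of weight at most $D_\ell$ is removed. It is nonincreasing in $t$ and in $\ell$. Set

$$I_\ell=\int_0^\infty g(\mu_\ell(t))\,dt,\qquad q_\ell=\min\{t\ge0:\mu_\ell(t)\le m-\tfrac43\sqrt m\}.$$

Given scores $s_j$, sort $J_\ell$ by decreasing score. Let $\mathrm{Top}_\ell(s_j)$ be the shortest initial segment of weight at least $3D_\ell$, or $J_\ell$ if there is none. Its weight is at most $4D_\ell$. We write

$$T_\ell(t)=\mathrm{Top}_\ell\big(b_j(t)/w_j\big).$$

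**Lemma 2.2.** *Let $X\subset J$ and $U\subset J_\ell$ be disjoint, and let $\gamma,\gamma'\ge0$. Suppose that $b_j(t)\le\gamma'w_j$ on $X\cap J_\ell$ and $b_j(t)\ge\gamma w_j$ on $U$. If $w(U)\ge3D_\ell$ or $\gamma=0$, then*

$$b(X,t)\le\mu_\ell(t)+(\gamma'-2\gamma)D_\ell.$$

**Proof:** For every $z$ admissible in (2.1), the jobs of $X$ contribute at least $b(X,t)-\gamma'D_\ell$ to the sum. Those of $U$ contribute at least $2\gamma D_\ell$. $\Box$

Let $\gamma$ be the smallest ratio $b_j(t)/w_j$ in $T_\ell(t)$ if this set has weight at least $3D_\ell$, and let $\gamma=0$ otherwise. The lemma with $\gamma'=\gamma$ gives

$$b(J\setminus T_\ell(t),t)\le\mu_\ell(t)-\gamma D_\ell,\qquad b_j(t)\le\gamma w_j\ \text{ on }J_\ell\setminus T_\ell(t).\tag{2.2}$$

To compare dyadic sums with integrals, we use that $tf(t)\le2\int_{t/2}^tf$ for nonincreasing $f\ge0$.

## 3 Quantization

By (2.2), postponing $T_\ell(t)$ controls the number of jobs longer than one threshold $t$. We now control all thresholds with only $O(L)$ sets.

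Set $d=2\lceil\log_2n\rceil+1$ and $A=\lceil\log_4d\rceil$. Define

$$\begin{aligned}
\lambda_+&=\lceil\sqrt{2md}\,\rceil, & x_*&=m-\lambda_+ &&\text{if } m\ge18d,\\
\lambda_+&=m, & x_*&=4^{-A}/m &&\text{if } m<18d.
\end{aligned}$$

Let $\Lambda=\{\lambda_+,\lambda_+/2,\dots,\lambda_-\}$, where $\lambda_-$ is the first term not exceeding $x_*/(2\lambda_+)$. In the first case $x_*\ge m/2$. In both cases $\lambda_+/\lambda_-\lesssim d^4$, so that $|\Lambda|\lesssim L$. The Chernoff bound $g(m-h)\le e^{-h^2/(2m)}$ in the first case, and $g(0)=0$ in the second, give

$$g(m-\lambda_+)\le n^{-2}.\tag{3.1}$$

**Definition 3.1.** *The quantization grid of job $j$ at level $\ell$ consists of the quantiles*

$$\widehat p_{j,\ell}(\lambda)=\min\{s\ge0:b_j(s)\le\lambda w_j/D_\ell\},\qquad\lambda\in\Lambda.$$

*We set $U_\ell^\lambda=\mathrm{Top}_\ell(\widehat p_{j,\ell}(\lambda))$.*

**Proposition 3.2.** *If $X$ is disjoint from $T_\ell(q_\ell)$ and from all the sets $U^\lambda_\ell$, then*

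$$g\big(b(X,t)-\lambda_-\big)\le g(\mu_\ell(t))+n^{-2}\qquad\text{for all }t\ge q_\ell.$$

*Moreover $g(x)\le e^{12}g(x-\lambda_-)$ for all $x\ge x_*$.*

**Proof:** The set $H_\lambda=\{j\in J_\ell:b_j(t)>\lambda w_j/D_\ell\}$ equals $\{j\in J_\ell:\widehat p_{j,\ell}(\lambda)>t\}$. It is therefore an initial segment of the order that defines $U^\lambda_\ell$. Call $\lambda$ *full* if $w(H_\lambda)\ge3D_\ell$. If $\lambda$ is full, then $U^\lambda_\ell\subset H_\lambda$ and $w(U^\lambda_\ell)\ge3D_\ell$. Otherwise $H_\lambda\subset U_\ell^\lambda$. There are three cases.

- If no $\lambda$ is full, Lemma 2.2 with $\gamma=0$ and $\gamma'=\lambda_-/D_\ell$ gives $b(X,t)\le\mu_\ell(t)+\lambda_-$.
- If the largest full value is $\lambda<\lambda_+$, use Lemma 2.2 with $U=U_\ell^\lambda$, $\gamma=\lambda/D_\ell$ and $\gamma'=2\gamma$. It gives $b(X,t)\le\mu_\ell(t)$.
- If $\lambda_+$ is full, then (2.2) holds at time $q_\ell$ with $\gamma D_\ell>\lambda_+$, because $b_j(q_\ell)\ge b_j(t)$. Hence $b(X,t)\le m-\lambda_+$ and (3.1) applies.

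For the second claim, every $y\in[x-\lambda_-,x]$ satisfies $y\ge x_*/2$ and $m-y\le2\lambda_+$. Lem A.1 with $h=2\lambda_+$ gives $g'(y)/g(y)\le24\lambda_+/x_*\le12/\lambda_-$. Integrate over this interval. $\Box$

## 4 Scheduling problem

From now on we fix an arbitrary informed policy, the *reference policy*, with finite cost $V$. In this section, start and completion times refer to it. Let $W(t)$ be the weight of its unfinished jobs at time $t$. Then

$$V=\int_0^\infty\mathbb EW(t)\,dt\ \ge\ \sum_jw_j\mathbb Ep_j.$$

The first lower bound comes from jobs that block the machines.

**Proposition 4.1.** *For all $\ell$ and $t$, one has $\mathbb P(W(t)>D_\ell)\ge g(\mu_\ell(t))$. Consequently*

$$\sum_{\ell\in\mathbb Z}D_\ell(I_\ell+q_\ell)\lesssim V.\tag{4.1}$$

**Proof:** Call a job long if $p_j>t$, and short otherwise. For $r\ge1$, let $h(r,x)=\mathbb P(\mathrm{Poi}(x)<r)$ if $x>0$ and $h(r,x)=1$ if $x\le0$. Let $h(0,x)=0$.

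Start from any state of the embedded chain. Consider the short jobs that are started before $r\ge1$ further long jobs have been started. We claim that their values $b_j(t)$ add up to at least $x$ with probability at most $h(r,x)$. By backward induction on the chain, it suffices to check that

$$b\,h(r-1,x)+(1-b)\,h(r,x-b)\le h(r,x)\qquad(x>0,\ 0\le b\le1).\tag{4.2}$$

Put $y=\min(b,x)$, and condition on whether a unit Poisson process has a point in $[0,y]$. This gives

$$h(r,x)\ge(1-e^{-y})\,h(r-1,x)+e^{-y}h(r,x-b).$$

Since $1-e^{-y}\le b$ and $h(r-1,x)\le h(r,x-b)$, inequality (4.2) follows.

A job finished by time $t$ is short. It is also started before the $m$-th long job, since after that no machine is free up to time $t$. If $W(t)\le D_\ell$, the finished jobs form a set $X$ with $b(X,t)\ge\mu_\ell(t)$. The claim with $r=m$ proves the first assertion.

Summing over $\ell$ and integrating yields $\sum_\ell D_\ell I_\ell\le\frac43V$. Finally $I_\ell\ge q_\ell\,g(m-\frac43\sqrt m)$. The last factor is positive for each $m\ge2$, and it has a positive limit by the central limit theorem. $\Box$

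The second lower bound comes from the work that short jobs bring to the machines left free. For $0\le\ell<N$, set

$$a_{j\ell}=\mathbb E\big[p_j\mathbf 1_{\{p_j\le q_\ell\}}\big],\qquad U_\ell=\mathrm{Top}_\ell(a_{j\ell}/w_j).$$

Let $\alpha_\ell$ be the largest ratio $a_{j\ell}/w_j$ on $J_\ell\setminus U_\ell$, or $0$ if this set is empty. Define

$$Z_\ell=\alpha_\ell D_\ell+\sum_{j\in J_{\ell+1}\setminus J_\ell}a_{j\ell}.$$

The following quantities depend on the reference policy and are used only in the analysis:

$$\sigma_\ell=\min\{t\ge0:\mathbb EW(t)\le D_\ell/2\},\qquad r_\ell=2(\sigma_\ell+q_\ell),\qquad F_\ell=m-b(J\setminus T_\ell(q_\ell),r_\ell).$$

They satisfy

$$F_\ell\ge\tfrac43\sqrt m,\qquad b_j(q_\ell)\le F_\ell w_j/D_\ell\quad\text{for all }j\notin T_\ell(q_\ell).\tag{4.3}$$

Indeed, (2.2) gives $F_\ell\ge\frac43\sqrt m+\gamma D_\ell$, which covers the jobs of $J_\ell$. For the other jobs, the right-hand side of the second inequality exceeds $1$.

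**Proposition 4.2.** *One has $\sum_{0\le\ell<N}D_\ell\,(r_\ell+Z_\ell/F_\ell)\lesssim V$.*

**Proof:** For $t<\sigma_\ell$ we have $D_\ell<2\mathbb EW(t)$. Hence $\sum D_\ell\sigma_\ell\le\frac83V$, and $\sum D_\ell r_\ell\lesssim V$ by (4.1). The nonincreasing function

$$H(s)=\mathbb EW(s)+\sum_\ell D_\ell\mathbf 1_{\{s<r_\ell\}}$$

therefore has integral $\lesssim V$.

Put $z_j(s)=\mathbb P(C_j>s)$. A job with $S_j\le s$ and $p_j>2s$ occupies its machine throughout $(s,2s]$. This event has probability at least $(1-z_j(s))b_j(2s)$. On any other machine, the jobs ending in $(s,2s]$ have total length at most $2s$. If $0<2s\le r_\ell$, we obtain from (4.3)

$$\begin{aligned}
\mathbb E\sum_jp_j\mathbf 1_{\{s<C_j\le2s\}}
&\le2s\Big(m-\sum_j(1-z_j(s))b_j(2s)\Big)\\
&\le2s\Big(F_\ell+\sum_{j\notin T_\ell(q_\ell)}z_j(s)b_j(q_\ell)\Big)\le2sH(s)\frac{F_\ell}{D_\ell}.
\end{aligned}\tag{4.4}$$

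Let $G_0,\dots,G_{N-1}$ be disjoint sets of jobs. Independence of $S_j$ and $p_j$ gives

$$(1-z_j(\sigma_\ell))\,a_{j\ell}\le\mathbb E\big[p_j\mathbf 1_{\{C_j\le r_\ell/2\}}\big].$$

Split this expectation according to the dyadic interval $(s,2s]$ containing $C_j$. For each $s$, apply (4.4) at the level that maximizes $D_\ell/F_\ell$ subject to $2s\le r_\ell$. The result is

$$\sum_\ell\frac{D_\ell}{F_\ell}\sum_{j\in G_\ell}(1-z_j(\sigma_\ell))\,a_{j\ell}\le\sum_{s\in2^{\mathbb Z}}2sH(s)\lesssim V.\tag{4.5}$$

We use (4.5) twice. For $G_\ell=J_{\ell+1}\setminus J_\ell$, we have $z_j(\sigma_\ell)\le1/2$ on $G_\ell$. This bounds the second part of $Z_\ell$.

Next take $G_\ell=U_\ell\setminus\bigcup_{k<\ell}U_k$. If $\alpha_\ell>0$, then $w(G_\ell)\ge3D_\ell-\frac43D_\ell$, and $a_{j\ell}\ge\alpha_\ell w_j$ on $G_\ell$. The inner sum in (4.5) is then at least $\alpha_\ell(w(G_\ell)-D_\ell/2)\ge\alpha_\ell D_\ell$. This bounds the first part. $\Box$

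## 5 Approximation of the optimal policy

### 5.1 Time discretization

For $0\le\ell<N$, set

$$M_\ell=\sum_{j:\,w_j>D_\ell/n}\mathbb Ep_j,\qquad\mathbb T_\ell=2^{\mathbb Z}\cap[M_\ell/n,\,nM_\ell].$$

The grid $\mathbb T_\ell$ has at most $d$ points. Exchanging the order of summation shows that

$$\sum_\ell D_\ell M_\ell/n\le\tfrac43\sum_jw_j\mathbb Ep_j\le\tfrac43V.\tag{5.1}$$

Let $\Gamma=21+6|\Lambda|+11A$, and let $B$ be the least integer with $4^B\ge448A^4\Gamma$. Then $A,\Gamma\lesssim L$ and $4^B\lesssim L^5$. For $t\in\mathbb T_\ell$, define

$$\phi_{\ell,t}(j)=\sum_{a=0}^{A-1}4^{a+1}\,\mathbf 1_{\{j\in T_{\ell-B-a}(t)\}}.$$

This number is large when $j$ is among the jobs most likely, per unit of weight, to last longer than $t$. It satisfies

$$\sum_jw_j\phi_{\ell,t}(j)\le16A\,4^{-B}D_\ell.\tag{5.2}$$

**Definition 5.1.** *For $0\le\ell<N$, let $K_\ell$ be the union of the following sets:*

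1. *$\{j:w_j\le D_\ell/n\}$, $T_\ell(q_\ell)$ and $U_\ell$;*
2. *$U_\ell^\lambda$ for $\lambda\in\Lambda$;*
3. *$T_{\ell-A}(t)$ for $t\in\mathbb T_\ell$;*
4. *if $\ell\ge A$, the supports of $\phi_{\ell-A,t}$ for $t\in\mathbb T_{\ell-A}$.*

*Set $X_\ell=J\setminus(K_0\cup\dots\cup K_\ell)$.*

We have $K_\ell\subset J_\ell$. Since $d\le4^A$, we also have $w(K_\ell)\le(15+4|\Lambda|)D_\ell$.

### 5.2 Description of the algorithm

A job is *waiting* if it has not been started. At every moment, define

$$\Pi_{\ell,t}=\prod_{j\text{ running}}\big(1+\phi_{\ell,t}(j)\big),\qquad\Phi_\ell=\sum_{t\in\mathbb T_\ell}\Pi_{\ell,t}.$$

The policy goes through phases $k=N-1,N-2,\dots,0$. A level $\ell\ge0$ is *active* in phase $k$ if $k-A<\ell\le k$. Phase $k$ has three steps.

1. **Reserves.** For each active $\ell$, draw a set $\mathcal R_{k,\ell}$ that contains each waiting job of $J_\ell$ independently with probability $4^{\ell-k}/\Gamma$. Redraw it until its weight is at most $8D_\ell$.

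2. **Held jobs.** A job is *held* if it lies in $K_\ell$, or in a reserve $\mathcal R_{k',\ell}$ already drawn, for some $\ell\le k$. The other waiting jobs are *eligible*.

3. **Starts.** While the eligible jobs have total weight greater than $D_k$, wait until a machine is free. Then start an eligible job that minimizes

$$\iota(j)=\sum_{\ell\text{ active}}\frac1{D_\ell\Phi_\ell}\sum_{t\in\mathbb T_\ell}\phi_{\ell,t}(j)\,\Pi_{\ell,t}.$$

Levels with $\mathbb T_\ell=\emptyset$ are omitted from this sum. The phase ends with its last start, and $\tau_k$ denotes its duration. The policy is non-anticipative.

**Lemma 5.2.** *After phase $k$, the waiting jobs lie in $J_k$ and have total weight at most $\Gamma D_k$. Each draw in step 1 succeeds with probability at least $1/2$.*

**Proof:** The held jobs lie in $J_k$ and weigh at most $\frac43(15+4|\Lambda|+8A)D_k$. The remaining eligible jobs weigh at most $D_k$ in total. This proves the first claim. The waiting weight at the beginning of phase $k$ is thus at most $\Gamma D_{k+1}$, and this also holds for $k=N-1$. A draw therefore has mean weight at most $4D_\ell$, and Markov's inequality applies. $\Box$

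Since $J_0=\emptyset$, every job is eventually started. Our main result is the following.

**Theorem 5.3.** *For $\beta\in(0,1]$, set*

$$\rho=(2d)^{1/m+\beta}\Big(1+\frac1{m\beta}\Big)^m.$$

*The expected cost of the policy above is $\lesssim L^7\rho\,V$, where $V$ is the cost of any informed policy.*

The policy does not depend on $\beta$. The choices $\beta=1/L$ and $\beta=1/\sqrt L$ give (1.1).

By Lemma 5.2, the cost of the policy is at most

$$\sum_jw_j\mathbb Ep_j+4\Gamma\sum_\ell D_\ell\,\mathbb E\tau_\ell.\tag{5.3}$$

It remains to bound $\mathbb E\tau_\ell$. Section 5.3 gives the estimates that hold however the eligible jobs are chosen. Section 5.4 exploits the index $\iota$, and Section 5.5 combines the two.

Fix $\ell$. All jobs started up to the end of phase $\ell$ belong to $X_\ell$. If $M_\ell=0$, these jobs have length zero and $\tau_\ell=0$. We therefore assume $M_\ell>0$.

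### 5.3 Duration of a phase

Call a job *counted* if it is started in phase $\ell$, or if it is started earlier and is longer than $q_\ell$. Once phase $\ell$ has lasted $q_\ell$, and until it ends, every machine is running a counted job. For $s>0$, set

$$\Sigma(s)=\sum_{j\text{ counted}}\min(p_j/s,1),\qquad u(s)=\frac1s\Big(4\Gamma Z_\ell+\int_0^sb\big(X_\ell,\max(v,q_\ell)\big)\,dv\Big).$$

The function $u$ is nonincreasing, and $su(s)$ is nondecreasing.

**Lemma 5.4.** *If $\tau_\ell>q_\ell+s$, then $\Sigma(s)\ge m$. For every integer $i\ge1$,*

$$\mathbb P(\Sigma(s)\ge i)\le2e\,\mathbb P\big(\mathrm{Poi}(\min\{u(s),M_\ell/s\})\ge i\big).$$

**Proof:** A job runs for at most $\min(p_j,s)$ in an interval of length $s$. This gives the first claim.

For the second, reveal the lengths along the embedded chain. The term of a job started before phase $\ell$ has conditional mean $s^{-1}\int_0^sb_j(\max(v,q_\ell))\,dv$. For a job started in phase $\ell$, the conditional mean is larger by at most $a_{j\ell}/s$.

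The jobs started in phase $\ell$ lie in $J_{\ell+1}\setminus U_\ell$ and weigh at most $4\Gamma D_\ell$. Their values $a_{j\ell}$ therefore add up to at most $4\Gamma Z_\ell$. Hence the sum of all conditional means is at most $u(s)$. It is also at most $\sum_{j\in X_\ell}\mathbb Ep_j/s\le M_\ell/s$. Apply Lemma A.2. $\Box$

Set $\theta_\ell=r_\ell+16\Gamma Z_\ell/F_\ell$.

**Lemma 5.5.** *One has*

$$\int_0^{nM_\ell}g(u(t)-\lambda_-)\,dt\lesssim\theta_\ell+\frac{M_\ell}n+I_\ell,\qquad\int_0^{nM_\ell}g(u(t))\,dt\lesssim\theta_\ell+\frac{M_\ell}n+I_{\ell-A}.$$

**Proof:** Let $\nu(v)=m-\sqrt m$ for $v\le\theta_\ell$, and $\nu(v)=b(X_\ell,v)$ for $v>\theta_\ell$. By (2.2),

$$b\big(X_\ell,\max(v,q_\ell)\big)\le\nu(v)\le m-\sqrt m\qquad\text{for all }v.$$

On $[r_\ell,\theta_\ell]$, the first inequality holds with a margin of at least $F_\ell-\sqrt m\ge F_\ell/4$. The integral of this margin is at least $4\Gamma Z_\ell$. Thus $u(t)\le t^{-1}\int_0^t\nu$ for $t\ge\theta_\ell$.

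Put $p=24/23$. By Lemma A.1, $g^{1/p}$ is convex on $(-\infty,m-\sqrt m]$. For $\lambda\ge0$ and $t\ge\theta_\ell$, Jensen's inequality gives

$$g(u(t)-\lambda)\le\Big(\frac1t\int_0^tg(\nu(v)-\lambda)^{1/p}\,dv\Big)^p.$$

Hardy's inequality [7, Theorem 327] states that $\int_0^\infty(t^{-1}\int_0^tf)^p\,dt\le(\frac p{p-1})^p\int_0^\infty f^p$ for $f\ge0$. We apply it to $f=g(\nu-\lambda)^{1/p}\mathbf 1_{[0,nM_\ell]}$, and use $g\le1$ on $[0,\theta_\ell]$. We get

$$\int_0^{nM_\ell}g(u(t)-\lambda)\,dt\lesssim\theta_\ell+\int_0^{nM_\ell}g\big(b(X_\ell,t)-\lambda\big)\mathbf 1_{\{t\ge q_\ell\}}\,dt.$$

For $\lambda=\lambda_-$, Proposition 3.2 concludes. For $\lambda=0$, Definition 5.1 and (2.2) give

$$b(X_\ell,t)\le\mu_{\ell-A}(t)\qquad(t\in\mathbb T_\ell).\tag{5.4}$$

The last integral is then at most $2M_\ell/n+\sum_{t\in\mathbb T_\ell}t\,g(\mu_{\ell-A}(t))\le2M_\ell/n+2I_{\ell-A}$. $\Box$

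### 5.4 Probability that all machines are blocked

For $t\in\mathbb T_\ell$, let $\mathcal S(t)$ be the event that $m$ jobs longer than $t$ run together at some moment up to the end of phase $\ell$. The next lemma is where adaptivity is used.

**Lemma 5.6.** *If $b(X_\ell,t)\le4^{-A}$, then*

$$\mathbb P(\mathcal S(t))\lesssim4^{-A}g(\mu_{\ell-A}(t))+\rho\sum_{a=0}^A4^{-a}g(\mu_{\ell-B-a}(t)).$$

**Proof:** Let $\mathcal L=\{j\in X_\ell:p_j>t\}$ and $b=b(X_\ell,t)$. We use the elementary bounds

$$\mathbb P(|\mathcal L|\ge i)\le b^i/i!,\qquad x^m/m!\le e\,g(x)\quad(0\le x\le1).\tag{5.5}$$

*Step 1: two exceptional events.* By (5.4) and (5.5), the event $|\mathcal L|>m$ has probability at most $e\,4^{-A}g(\mu_{\ell-A}(t))$.

Consider a phase $k$ with $\ell\le k<\ell+A$. Call it *bad* if at least $3A\Gamma4^{k-\ell}$ jobs of $\mathcal L\cap J_\ell$ are waiting when it begins, and $\mathcal R_{k,\ell}$ contains none of them. Condition on all lengths and all earlier draws. A single draw misses these jobs with probability at most $e^{-3A}$. By Lemma 5.2, the phase is bad with conditional probability at most $2e^{-3A}$.

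Now $2Ae^{-3A}\le4^{-A}$. So the event that $|\mathcal L|=m$ and some phase is bad also has probability at most $e\,4^{-A}g(\mu_{\ell-A}(t))$.

In Steps 2 and 3 we assume that $\mathcal S(t)$ occurs, that $|\mathcal L|=m$, and that no phase is bad. We consider only the starts up to and including the last start of a job of $\mathcal L$.

*Step 2: few running jobs come from each phase.* All jobs of $\mathcal L$ are started by the end of phase $\ell$. None of them can lie in a reserve $\mathcal R_{k,\ell}$, since that reserve is held until then.

At the beginning of phase $k$, at most $4\Gamma4^{k-\ell}$ waiting jobs lie outside $J_\ell$, by Lemma 5.2. Hence, for $\ell\le k<\ell+A$, at most $7A\Gamma4^{k-\ell}$ jobs of $\mathcal L$ are waiting at the beginning of phase $k$.

Each job of $\mathcal L$ keeps running until all $m$ of them have been started. There are only $m$ machines. Consequently, the running jobs outside $\mathcal L$ never outnumber the waiting jobs of $\mathcal L$.

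Let $k(j)$ be the phase in which job $j$ is started. Just after each start under consideration,

$$\sum_{\substack{j\text{ running}\\k(j)<\ell+A}}\frac{D_\ell}{D_{k(j)}}\le A\cdot7A\Gamma+7A\Gamma\le14A^2\Gamma.\tag{5.6}$$

The first term counts the jobs of $\mathcal L$, phase by phase. The second counts the other running jobs: in phase $k$ there are at most $7A\Gamma4^{k-\ell}$ of them, and each has $k(j)\ge k$.

*Step 3: the potential stays below $2d$.* A superscript $(j)$ denotes a value just before the start of job $j$. By (5.2), $\sum_jw_j\iota(j)\le16A^24^{-B}$ at every decision. In phase $k$ the eligible jobs weigh more than $D_k$, so the chosen job has index at most $16A^24^{-B}/D_k$. If $\ell\le k(j)<\ell+A$, then level $\ell$ is active and

$$\sum_{s\in\mathbb T_\ell}\phi_{\ell,s}(j)\,\Pi^{(j)}_{\ell,s}\le16A^24^{-B}\frac{D_\ell}{D_{k(j)}}\,\Phi^{(j)}_\ell.\tag{5.7}$$

If $k(j)\ge\ell+A$, the left-hand side is zero, because $K_{\ell+A}$ was held.

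Expand the product $\Pi_{\ell,s}$ telescopically in the order of the starts. A job that is running now and was started before $j$ was also running when $j$ started. Therefore

$$\Pi_{\ell,s}\le1+\sum_{j\text{ running}}\phi_{\ell,s}(j)\,\Pi^{(j)}_{\ell,s}.$$

Initially $\Phi_\ell\le d$, and completions cannot increase $\Phi_\ell$. Suppose that $\Phi_\ell\le2d$ at all times before a given start. Just after that start, (5.6) and (5.7) give

$$\Phi_\ell\le d+2d\cdot16A^24^{-B}\cdot14A^2\Gamma\le2d.$$

By induction, this bound holds when the last job of $\mathcal L$ has been started. In particular,

$$\prod_{j\in\mathcal L}\big(1+\phi_{\ell,t}(j)\big)\le2d.\tag{5.8}$$

*Step 4: probability of (5.8).* Condition (5.8) involves only the lengths. Put $\eta=1/m+\beta$. A union bound over the $m$-subsets of $X_\ell$ gives

$$\mathbb P\big(|\mathcal L|=m\text{ and (5.8)}\big)\le\frac{(2d)^\eta}{m!}\Big(\sum_{j\in X_\ell}b_j(t)\big(1+\phi_{\ell,t}(j)\big)^{-\eta}\Big)^m.\tag{5.9}$$

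Let $a(j)$ be the least $a\in\{0,\dots,A\}$ such that $j\notin T_{\ell-B-a'}(t)$ whenever $a\le a'<A$. Then $1+\phi_{\ell,t}(j)\ge4^{a(j)}$. Set

$$y=\max_{0\le a\le A}4^{-a/m}\min\{\mu_{\ell-B-a}(t),1\}.$$

For every $a\ge0$, we have $b(\{j\in X_\ell:a(j)\le a\},t)\le4^{a/m}y$. This follows from $b\le1$, together with (2.2) if $a<A$ and with (5.4) if $a\ge A$.

Write $4^{-\eta a(j)}=(1-4^{-\eta})\sum_{a\ge a(j)}4^{-\eta a}$. The sum in (5.9) is then at most

$$y\,(1-4^{-\eta})\sum_{a\ge0}4^{-\beta a}=y\,\frac{1-4^{-\eta}}{1-4^{-\beta}}\le y\,\frac\eta\beta=y\Big(1+\frac1{m\beta}\Big),$$

where we used the concavity of $x\mapsto1-4^{-x}$. Thus (5.9) is at most $\rho\,y^m/m!$. By (5.5), $y^m/m!\le e\sum_{a=0}^A4^{-a}g(\mu_{\ell-B-a}(t))$. $\Box$

### 5.5 Proof of the approximation guarantee

We now prove Theorem 5.3. Start from

$$\mathbb E\tau_\ell\le q_\ell+2\int_0^\infty\mathbb P(\tau_\ell>q_\ell+2t)\,dt.$$

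Since $g(x)\le x^2/2$, Lemma 5.4 bounds the integral over $t\ge nM_\ell$ by $eM_\ell/n$. The intervals $[t,2t]$ with $t\in\mathbb T_\ell$ cover $[2M_\ell/n,nM_\ell]$. The grid points below $q_\ell$ add up to at most $2q_\ell$. Hence

$$\mathbb E\tau_\ell\lesssim q_\ell+M_\ell/n+\Upsilon_1+\Upsilon_2.$$

Here $\Upsilon_1$ is the sum of $t\,\mathbb P(\tau_\ell>q_\ell+2t)$ over the points $t\in\mathbb T_\ell$ with $t\ge q_\ell$ and $u(t)\ge x_*$. The term $\Upsilon_2$ is the same sum over those with $t\ge q_\ell$ and $u(t)<x_*$.

*The term $\Upsilon_1$.* Lemma 5.4 and the second part of Proposition 3.2 bound each probability by $2e^{13}g(u(t)-\lambda_-)$. By Lemma 5.5,

$$\Upsilon_1\lesssim\theta_\ell+M_\ell/n+I_\ell.$$

*The term $\Upsilon_2$ when $m\ge18d$.* Each probability is at most $2e\,n^{-2}$, by Lemma 5.4 and (3.1). Thus $\Upsilon_2\lesssim M_\ell/n$.

*The term $\Upsilon_2$ when $m<18d$.* Now $x_*=4^{-A}/m$. Put $s=t/(m+1)$. We claim that

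$$\{\tau_\ell>q_\ell+2t\}\subset\{\Sigma(s)\ge m+1\}\cup\mathcal S(t).$$

Suppose that $\tau_\ell>q_\ell+2t$ and $\Sigma(s)<m+1$. At most $m$ counted jobs are longer than $s$, and the other counted jobs have total length less than $t$. Counted jobs fill all machines during an interval of length $2t$. So, for a total time greater than $t$, all machines run counted jobs longer than $s$. There are then exactly $m$ such jobs, they run together, and each is longer than $t$. This proves the claim.

We have $u(s)\le(m+1)u(t)\le(m+1)x_*$. Also $\mathbb P(\mathrm{Poi}(x)\ge m+1)\le\frac x{m+1}g(x)$. Lemma 5.4 therefore gives

$$\mathbb P(\Sigma(s)\ge m+1)\le2e\,x_*\,g(u(s)).$$

By Lemma 5.5, these events contribute to $\Upsilon_2$ at most

$$4e(m+1)x_*\int_0^{nM_\ell}g(u(v))\,dv\lesssim4^{-A}\big(\theta_\ell+M_\ell/n+I_{\ell-A}\big).$$

Since $t\ge q_\ell$, we have $b(X_\ell,t)\le u(t)\le4^{-A}$. Lemma 5.6 thus applies to $\mathcal S(t)$.

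*Conclusion.* In all cases,

$$\mathbb E\tau_\ell\lesssim\theta_\ell+\frac{M_\ell}n+I_\ell+4^{-A}I_{\ell-A}+\rho\sum_{a=0}^A4^{-a}I_{\ell-B-a}.$$

Multiply by $D_\ell$ and sum over $\ell$. By (4.1), Proposition 4.2 and (5.1),

$$\sum_\ell D_\ell\,\mathbb E\tau_\ell\lesssim\big(\Gamma+\rho A4^B\big)V\lesssim L^6\rho\,V.$$

Substituting in (5.3) proves the theorem. $\Box$

**Remark 5.7.** The theorem also holds when jobs have known release dates. Add to $K_\ell$ the set $\mathrm{Top}_\ell$ of the release dates, and increase $\Gamma$ by $6$. Do not begin phase $\ell$ before the last release date $\varrho_\ell$ of $X_\ell$. At any time before $\varrho_\ell$, the unreleased jobs weigh more than $D_\ell$. Hence $\sum_\ell D_\ell\varrho_\ell\le\frac43V$, and the delays add only $O(\Gamma V)$ to (5.3). The rest of the proof is unchanged.

### 5.6 Implementation

The number $N$ of phases is polynomial in the size of the input. The value (2.1) is that of a fractional knapsack problem and is found by sorting. The time $q_\ell$ and all the quantiles are either zero or possible lengths of jobs. Each level requires polynomially many further sorts. The products $\Pi_{\ell,t}$ are integers of polynomial length. Each reserve needs at most two draws on average. The policy therefore runs in expected polynomial time.

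## 6 Example

In this section $m\ge2$ is fixed, all weights are equal to $1$, and $c,C$ denote positive constants that depend only on $m$. A *list policy* starts the jobs in an order chosen in advance.

**Proposition 6.1.** *Each of the following holds for infinitely many $n$.*

1. *On some instance, every list policy costs at least $c\ln n/\ln\ln n$ times the best non-anticipative policy.*
2. *On some instance, every non-anticipative policy costs at least $c(\ln n/\ln\ln n)^{1/m}$ times the best informed policy.*

Together with Theorem 5.3, the second part determines the worst-case value of learning the lengths at the start times. It is a factor $(\ln n)^{1/m}$, up to powers of $\ln\ln n$.

**Proof:** Let $h$ be a large power of $2$, let $k\in\{h,h^m\}$, and set $n=h^{km+2}$. Take sets $G_1,\dots,G_k$ of $n/h$ jobs each, to be specified below. Put $\nu_i=h^{-i}$ and $t_i=\nu_i^{-m}$. For each $i$ with $j\in G_i$, job $j$ has length $t_i$ with probability $\nu_ih/n$. Otherwise its length is zero. The expected number of nonzero jobs is at most $2/h$.

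*An informed policy of cost at most $Ckn/h$.* Start jobs without idling, in any order. When the first nonzero job appears, with length $t_i$, move the waiting jobs of $G_i$ to the end of the order.

The lengths themselves contribute $\sum_it_i\nu_i\le kn/h$ to the cost. Suppose that there are exactly $m$ nonzero jobs, all of length $t_i$. This has probability at most $\nu_i^m$. Only jobs of $G_i$ are then delayed, each by at most $t_i$. These events contribute at most $kn/h$ in total.

In every other outcome, bound each start time by the sum, over all $m$-sets of nonzero jobs, of the smallest length in the set. Each such set either has unequal lengths or leaves out a nonzero job. Over these outcomes, the expectation of the sum is at most

$$\sum_it_i\Big(\nu_i\cdot\frac{2\nu_i}h\cdot(2\nu_i)^{m-2}+\nu_i^m\cdot\frac2h\Big)\le\frac{Ck}h.$$

Multiplying by $n$ gives the announced bound.

*A criterion for cost at least $ckn$.* For an $m$-set $\mathcal L\subset G_i$, consider the outcome in which the jobs of $\mathcal L$ have length $t_i$ and all other jobs have length zero. It has probability at least $\frac12(\nu_ih/n)^m$.

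Fix a policy and its random seed. Call $(i,\mathcal L)$ *costly* if, in this outcome, at most $n/2$ jobs start before $t_i$. Each costly pair contributes at least $\frac n4(h/n)^m$ to the cost. If there are $ck(n/h)^m$ costly pairs, the policy therefore loses a factor $ch$ against the informed policy above.

*Proof of 1.* Take $k=h$ and let the $G_i$ partition the jobs. A nonzero job now has a known length, so the informed policy above is non-anticipative. For any list, at least $k/3$ of the sets $G_i$ have a quarter or more of their jobs in the first half of the list. For each such $i$, any $m$ of these jobs give a costly pair. Finally, $\ln n=(hm+2)\ln h$ gives $h\ge c\ln n/\ln\ln n$.

*Proof of 2.* Take $k=h^m$. Split the jobs into $h^2$ equal classes, indexed by the plane over the field with $h$ elements. Let the $G_i$ be the unions of classes given by the graphs of the polynomials of degree less than $m$.

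Let $\mathcal L$ be a uniform $m$-set of jobs. Run a non-anticipative policy in the fictitious situation where the jobs of $\mathcal L$ never end and all others have length zero. If the policy stops starting jobs, or reaches a history on which it is undefined, list the remaining jobs in a fixed order. This produces an order of $J$ in which each choice depends only on which earlier jobs belong to $\mathcal L$.

By symmetry, the first half of this order contains $\mathcal L$ with probability $\binom{n/2}m/\binom nm\ge2^{-m-1}$. Two jobs of $\mathcal L$ share their first coordinate with probability at most $m^2/h$. For large $h$, there are thus at least $cn^m$ sets $\mathcal L$ that lie in the first half and have distinct first coordinates.

By interpolation, each such set is contained in some $G_i$. In the outcome attached to $(i,\mathcal L)$, the policy behaves before time $t_i$ as in the fictitious run. The pair is therefore costly. We have found $cn^m=ck(n/h)^m$ costly pairs, and $\ln n=(mh^m+2)\ln h$ gives $h\ge c(\ln n/\ln\ln n)^{1/m}$. $\Box$

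## Appendix A. Poisson tail estimates

**Lemma A.1.** *If $x>0$ and $h\ge\max(m-x,\sqrt m)$, then $g'(x)\le6h\,g(x)/x$. The function $g^{23/24}$ is convex on $(-\infty,m-\sqrt m]$.*

**Proof:** Since $g'(x)=e^{-x}x^{m-1}/(m-1)!$, a change of variable gives

$$\frac{g(x)}{xg'(x)}=\int_0^1(1-v)^{m-1}e^{xv}\,dv.$$

For $v\le1/(2h)$, the inequality $\ln(1-v)\ge-v-v^2$ shows that the integrand is at least $e^{-hv-h^2v^2}\ge e^{-3/4}$. The integral is thus at least $1/(6h)$.

For $0<x\le m-\sqrt m$, take $h=m-x\ge\sqrt2$. Then $g''=g'(h-1)/x$, and

$$g\,g''\ge\frac{h-1}{6h}(g')^2\ge\frac1{24}(g')^2.$$

This means that $(g^{23/24})''\ge0$. The function $g^{23/24}$ is nondecreasing and vanishes at $0$, so its extension by zero is still convex. $\Box$

The next lemma is a Poisson form of an inequality of Bentkus [4], and the proof follows his method. For the general theory of the processes considered in [14], see [5].

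**Lemma A.2.** *Let $Y_1,\dots,Y_n$ be an adapted sequence with values in $[0,1]$. Let $y_k$ be the conditional mean of $Y_k$ given the past, and assume that $\sum_ky_k\le x$ almost surely. Then, for every integer $i\ge1$,*

$$\mathbb P\Big(\sum_kY_k\ge i\Big)\le2e\,\mathbb P(\mathrm{Poi}(x)\ge i).$$

**Proof:** We may assume $x>0$. A convex function $f$ lies below the line through $(0,f(0))$ and $(1,f(1))$ on $[0,1]$, and above it at the integers. Hence $\mathbb Ef(Y)\le\mathbb Ef(\mathrm{Poi}(\mathbb EY))$ for every $[0,1]$-valued variable $Y$.

Let $f$ be convex and nondecreasing, and put $\psi(s,v)=\mathbb Ef(s+\mathrm{Poi}(v))$. The previous inequality shows that $\psi(Y_1+\dots+Y_k,\ x-y_1-\dots-y_k)$ is a supermartingale. Therefore $\mathbb Ef(\sum_kY_k)\le\mathbb Ef(\mathrm{Poi}(x))$.

The sequence $G(k)=\mathbb P(\mathrm{Poi}(x)\ge k)$, $k\in\mathbb Z$, is log-concave. Thus $G(k)\le G(i)\,\vartheta^{k-i}$ for all $k$, where $\vartheta=G(i+1)/G(i)\in(0,1)$. Take $h=\lfloor1/(1-\vartheta)\rfloor$ and $f(s)=(s-i+h)^+/h$. Then

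$$\mathbb P\Big(\sum_kY_k\ge i\Big)\le\frac1h\sum_{k>i-h}G(k)\le G(i)\,\frac{\vartheta^{1-h}}{h(1-\vartheta)}.$$

Finally, $\vartheta\ge1-1/h$ gives $\vartheta^{1-h}\le e$, and $h(1-\vartheta)\ge1/2$. $\Box$
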